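# Finite presentation of Torelli groups in genus and rank at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Torelli group of a surface of genus $g\ge4$ is finitely presented, and indeed of type $\mathrm F_{g-2}$. We also prove that the Torelli subgroup $\mathrm{IA}_r$ of the automorphism group of a free group is finitely presented for $r\ge4$, and that the Johnson kernel is finitely presented for $g\ge8$.

## 1. Introduction

Let $\Sigma_g^b$ be a compact oriented surface of genus $g$ with $b\le1$ boundary components; we omit $b$ when it is $0$. The Torelli group $\mathcal I_g^b$ is the kernel of $\mathrm{Mod}_g^b\to \mathrm{Sp}_{2g}(\mathbb Z)$. For the free group $\mathbb F_r$, let $\mathrm{IA}_r$ and $\mathrm{IO}_r$ be the kernels of the maps from $\mathrm{Aut}(\mathbb F_r)$ and $\mathrm{Out}(\mathbb F_r)$ to $\mathrm{GL}_r(\mathbb Z)$. A group has *type* $\mathrm F_n$ if it has a classifying space with finite $n$-skeleton. Type $\mathrm F_2$ means finitely presented.

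The fatgraph cocycles $j$ and $m$ compared by Kuno [Ku] belong to a program of Morita and Penner [MP] that studies $\mathcal I_g^1$ through an infinite classifying space, the complex of homology-marked fatgraphs. The underlying question is whether finitely many relations suffice to present this group. It is Problem 29 in Birman's book [Bi] and appears in the problem lists of Kirby and Morita; see [G2].

**Previous results.**

- Johnson [J2] proved that $\mathcal I_g^b$ is finitely generated for $g\ge3$. Mess [Mes] proved that $\mathcal I_2$ is free of infinite rank.
- Following work of Minahan and Putman on rational $H_2$, Gaifullin proved that $H_k(\mathcal I_g^b;\mathbb Z)$ is finitely generated for $k\le g-2$ [G1] and for $(k,g)=(2,3)$ [G2]. Finite presentability remained open for every $g\ge3$.
- Magnus [Ma] proved that $\mathrm{IA}_r$ is finitely generated, and Krstić and McCool [KM] that $\mathrm{IA}_3$ is not finitely presented. Ershov [Er] proved finite presentability of certain larger subgroups for $r\ge26$. He records that for $r\ge4$ even the finite dimensionality of $H_2(\mathrm{IA}_r;\mathbb Q)$ was open.
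- Ershov–He and Church–Ershov–Putman proved that the Johnson kernel is finitely generated, the latter for all $g\ge4$ [CEP].

**New results.**

**Theorem A.** *For $g\ge4$ and $b\le1$, the group $\mathcal I_g^b$ is of type $\mathrm F_{g-2}$. In particular it is finitely presented.*

**Theorem B.** *For $r\ge4$, the groups $\mathrm{IA}_r$ and $\mathrm{IO}_r$ are finitely presented.*

Since $\mathrm{IA}_2\cong\mathbb F_2$, the group $\mathrm{IA}_r$ is finitely presented exactly when $r\ne3$.

**Theorem C.** *For $n\ge2$, $g\ge3n+2$ and $b\le1$, every subgroup of $\mathcal I_g^b$ containing its commutator subgroup is of type $\mathrm F_n$.*

Theorem C applies to the Johnson kernel and the Chillingworth subgroup, which are the kernels of $j$ and $m$ on $\mathcal I_g^1$. We do not decide whether $\mathcal I_3$ is finitely presented.

**Method.** From Gaifullin [G1] we take the plan of controlling one transvection with the complex of homologous curves and then using bounded generation. His argument uses the action of $\mathrm{Sp}_{2g}(\mathbb Z)$ on homology. On the relations of a presentation there is no such action: each identity in $\mathrm{Sp}_{2g}(\mathbb Z)$ holds only modulo finitely many relations, and these errors can accumulate.

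We encode this as an action by germs on a compact space (§3). We control the errors using the centrality of $K_2$ over an infinite product of copies of $\mathbb Z$ (§2). Section 4 proves that the complexes of homologous curves and spheres are simply connected. Sections 5–7 prove the three theorems.

## 2. Actions by germs

Let $X$ be a compact Hausdorff space with a base point $o$. In this section, maps are continuous maps $(X,o)\to(X,o)$, and neighborhoods are neighborhoods of $o$, not necessarily open. A *germ action* of a group $Q$ is a homomorphism from $Q$ to the monoid of germs of maps at $o$.

A *frame* for a finitely generated subgroup $P\le Q$ is a finite list of maps representing monoid generators of $P$. For a word $w$ in a frame $(f_s)$, write $f_w$ for the composite. A set is *invariant* if each $f_s$ maps it into itself.

- $P$ is *stable* if it has arbitrarily small invariant neighborhoods.
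- The action of $Q$ is *isolating* if some neighborhood contains no nonempty invariant set other than $\{o\}$.

Every map representing an element of $P$ agrees near $o$ with some $f_w$, so it preserves all sufficiently small invariant sets. Hence both notions are independent of the frame, and finitely generated subgroups of stable groups are stable.

**Lemma 2.1.** *If $P$ and $\langle t\rangle$ are stable and $t$ normalizes $P$, then $\langle P,t\rangle$ is stable.*

*Proof.* Take a frame $(f_s)$ for $P$ and maps $f_\pm$ representing $t^{\pm1}$. On every small neighborhood $O$ we have $f_\pm f_s=f_{w(\pm,s)}f_\pm$ for suitable words $w(\pm,s)$. Choose a $P$-invariant neighborhood $O_2\subset O$ and a $\langle t\rangle$-invariant neighborhood $O_1\subset O_2$. Then $O_3=\bigcup_w f_w(O_1)$ lies in $O_2$ and is $P$-invariant. Induction on the length of $w$ gives $f_\pm f_w(O_1)\subset O_3$. ∎

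Now let $Q=\mathrm{SL}_r(\mathbb Z)$ with $r\ge4$, or $Q=\mathrm{Sp}_{2g}(\mathbb Z)$ with $g\ge3$. Write $x_\alpha(k)$ for its root elements. For a commutative ring $R$, the Steinberg group $\mathrm{St}(R)$ of the same type has generators $x_\alpha(a)$, $a\in R$. Its relations are additivity in $a$ and the Chevalley commutator relations for non-opposite roots. We use two theorems.

- **Bounded generation** [CK, Ta]. There are roots $\alpha_1,\dots,\alpha_\ell$ with $Q=x_{\alpha_1}(\mathbb Z)\cdots x_{\alpha_\ell}(\mathbb Z)$.
- **Centrality of $K_2$** [vdK, Lav]. For every commutative ring $R$, the kernel of the map from $\mathrm{St}(R)$ to $\mathrm{SL}_r(R)$, respectively $\mathrm{Sp}_{2g}(R)$, is central.

**Theorem 2.2.** *Suppose a germ action of such a group $Q$ is isolating and every root subgroup $x_\alpha(\mathbb Z)$ is stable. Then $o$ is an isolated point of $X$.*

*Proof.* Let $S=\{x_\alpha(\pm1)\}$, choose a frame $(f_s)_{s\in S}$, and put $J=S\times Q$.

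*Step 1: a representation of the Steinberg group.* Call a family of maps $(h_j)_{j\in J}$ *uniform* if for each neighborhood $O$ there is a neighborhood that every $h_j$ maps into $O$. Identify two uniform families if they agree termwise on a single neighborhood. The classes form a monoid $\mathcal E$ under termwise composition.

Let $P\le Q$ be stable and finitely presented. Given $(p_j)\in P^J$, write each $p_j$ as a word $w_j$ in a frame for $P$. The family $(f_{w_j})$ is uniform by stability. The finitely many defining monoid relations of $P$ hold on some invariant neighborhood, so the class of this family does not depend on the words. We obtain a homomorphism $\theta_P:P^J\to\mathcal E$. Taking unions of frames shows that $\theta_P$ is independent of the frame and compatible with passage to finitely presented subgroups.

Any two non-opposite roots lie in a common positive system. The root subgroups of that system generate a finitely generated nilpotent group $P$. Adding them in order of decreasing height and using Lemma 2.1, we see that $P$ is stable. Each Steinberg relation over $\mathbb Z^J$ holds in one of these groups $P^J$. The homomorphisms for the root subgroups therefore combine to a homomorphism
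$$\theta:\mathrm{St}(\mathbb Z^J)\to\mathcal E .$$

*Step 2: the error terms.* Write each $q\in Q$ as $\prod_i x_{\alpha_i}(k_i(q))$, with all $k_i(1)=0$. Let $b_q$ be the corresponding composite of powers of the $f_s$. The families $(b_q)$, $(b_{sq})$ and $(f_s)$, indexed by $(s,q)\in J$, represent $\theta(\mathbf b)$, $\theta(\mathbf b')$ and $\theta(\mathbf s)$ for elements of $\mathrm{St}(\mathbb Z^J)$. The first two are products of $\ell$ generators. The third is $\prod_\alpha x_\alpha(\varepsilon_\alpha)$, where $\varepsilon_\alpha(s,q)=\pm1$ if $s=x_\alpha(\pm1)$ and is $0$ otherwise.

The element $\kappa=\mathbf b'^{-1}\mathbf s\mathbf b$ maps to $1\in Q^J$, so it is central. Represent $\theta(\kappa)$ by a family $(p_j)$. Each $p_j$ is the identity on a neighborhood depending on $j$. Moreover, on a single neighborhood $O$ we have
$$f_s b_q=b_{sq}\,p_{(s,q)},\qquad f_sp_j=p_jf_s\qquad\text{for all }s,q,j. \tag{1}$$
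Shrink $O$ so that it contains no nonempty invariant set but $\{o\}$. Choose a closed neighborhood $O_1\subset O$ with $b_q(O_1)\subset O$ for all $q$.

*Step 3: compactness.* Suppose $z\in O_1$ is fixed by every $p_j$. By (1), the set $\{b_q(z):q\in Q\}$ is invariant. It lies in $O$ and contains $z$, so $z=o$.

Choose an open neighborhood $O_2$ with $f_s(O_2)\subset O_1$ for all $s$. The compact set $O_1\setminus O_2$ misses the intersection of the closed sets $\mathrm{Fix}(p_j)$. So there is a finite $J_0\subset J$ with
$$Z:=O_1\cap\bigcap_{j\in J_0}\mathrm{Fix}(p_j)\subset O_2 .$$
By the second identity in (1), $Z$ is invariant. Hence $Z=\{o\}$. But $Z$ is a finite intersection of neighborhoods. ∎

## 3. The space of relations

Let $n\ge2$ and let $N$ be a group of type $\mathrm F_{n-1}$. Choose a $K(N,1)$ complex $B$ with finite $(n-1)$-skeleton $Y$, and put
$$\Pi=\pi_{n-1}(Y),\qquad M=\ker\big(\Pi\to\pi_{n-1}(B)\big).$$
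For $n=2$, the group $\Pi$ is free and $M$ is the group of relations of $N$.

Let $X$ be the set of $\pi_1(Y)$-invariant subgroups of $M$, with base point $o=M$. It is closed in $\{0,1\}^M$ and hence compact. For $n=2$ it is a subspace of Grigorchuk's space of marked groups. Write $\langle\!\langle K\rangle\!\rangle$ for the element of $X$ generated by $K\subset M$.

The sets $X_K=\{L\in X:K\subset L\}$, with $K$ finite, form a neighborhood basis at $o$. If $o$ is isolated, then $M=\langle\!\langle K\rangle\!\rangle$ for a finite $K$. Attaching $n$-cells to $Y$ along $K$ then shows that $N$ is of type $\mathrm F_n$.

By cellular approximation, each automorphism of $N$ is realized by a based map $f:Y\to Y$. Define a continuous map of $(X,o)$ by
$$f^\sharp(L)=M\cap f_*^{-1}(L).$$
Suppose $f$ and $f'$ realize the same outer automorphism. They are then freely homotopic in a finite subcomplex $B_0\supset Y$ of $B$. The kernel of $\Pi\to\pi_{n-1}(B_0)$ is $\langle\!\langle K\rangle\!\rangle$, where $K$ is the finite set of attaching classes of the $n$-cells of $B_0$. Modulo this kernel, $f_*$ and $f'_*$ differ by the action of an element of $\pi_1(Y)$. Hence $f^\sharp=f'^\sharp$ on $X_K$.

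We thus obtain a germ action of $\mathrm{Out}(N)$, in which $f^\sharp$ represents the inverse of the class realized by $f$.

**Proposition 3.1.** *Let $1\to N\to G\to Q\to1$ be exact, with $G$ of type $\mathrm F_n$ and $Q$ of type $\mathrm F_\infty$. Then the germ action of $Q$ on $(X,o)$ is isolating.*

*Proof.* Choose a finite monoid presentation of $G$. For each generator $s$, choose $f_s$ realizing conjugation by $s$. Include among the generators the images of monoid generators $\gamma$ of $\pi_1(Y)$. For these, take $f_\gamma$ freely homotopic to the identity along $\gamma$, so that $f_{\gamma*}$ is the usual action of $\gamma$.

For finite $K\subset M$, let $L_K$ be the smallest element of $X$ that contains $K$ and is mapped into itself by every $f_{s*}$. It suffices to find $K$ with $L_K=M$. Indeed, the intersection of the members of a nonempty invariant subset of $X_K$ contains $L_K$.

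Each defining relation of $G$ gives a based homotopy in a finite subcomplex of $B$. So for all sufficiently large $K$, the maps $f_{s*}$ define an action of $G$ on $\Pi/L_K$. The usual action of $\pi_1(Y)$ factors through it. Put $A_K=M/L_K$. We construct compatible classes $c_K\in H^n(N;A_K)^Q$.

- If $n=2$, then $M$ acts trivially by conjugation on $\Pi/L_K$. Thus $A_K\to\Pi/L_K\to N$ is a central extension on which $G$ acts. Let $c_K$ be its class.
- If $n\ge3$, then $M$ is the module of cycles in $C_{n-1}(\widetilde Y)$, and $H^n(N;A_K)$ is the cokernel of
$$\mathrm{Hom}_N(C_{n-1}(\widetilde Y),A_K)\to\mathrm{Hom}_N(M,A_K).$$
Let $c_K$ be the class of the quotient map. It is invariant because the quotient map intertwines $f_{s*}$ with $s$.

The $G$-modules $A_K$ have direct limit zero. The finiteness hypotheses therefore give
$$\varinjlim H^q(N;A_K)=0\quad(q<n),\qquad \varinjlim H^n(G;A_K)=0 .$$
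Since $H^*(Q;-)$ commutes with direct limits, the limit of the Lyndon–Hochschild–Serre spectral sequences has zero rows below row $n$. It follows that $\varinjlim H^n(N;A_K)^Q=0$. So some $c_K$ vanishes.

For this $K$, the group $A_K$ is a retract of the finitely generated group $\Pi/L_K$ if $n=2$. It is a quotient of the finitely generated module $C_{n-1}(\widetilde Y)$ if $n\ge3$. In either case, adding finitely many elements to $K$ gives $L_K=M$. ∎

Arithmetic groups are of type $\mathrm F_\infty$ by Borel–Serre. Combining the results so far gives our criterion.

**Corollary 3.2.** *Let $1\to N\to G\to Q\to1$ be exact, with $Q$ as in Theorem 2.2, $G$ of type $\mathrm F_n$ and $N$ of type $\mathrm F_{n-1}$. If all root subgroups are stable on $(X,o)$, then $N$ is of type $\mathrm F_n$.*

We will check stability as follows. Let $f_\pm$ realize $t^{\pm1}$. Then $\langle t\rangle$ is stable provided that:

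> **(S)** For each finite $K\subset M$ there are $L\in X$ and a finite $K'\subset M$ with $K\subset L\subset\langle\!\langle K'\rangle\!\rangle$ and $f_{\pm*}(L)\subset L$.

Indeed, $\{L'\in X:L'\supset L\}$ is then invariant and lies between $X_{K'}$ and $X_K$.

## 4. Homologous curves and homologous spheres

Let $\mathbb M$ be either $\Sigma_r$ or $\#^r(S^1\times S^2)$. A *wall* is an isotopy class of essential simple closed curves, respectively essential embedded 2-spheres. In a manifold with boundary, walls must also be non-peripheral.

A *system* is a finite set of disjoint walls, and its *regions* are the components of the cut manifold. Systems containing a given system correspond to tuples of possibly empty systems in its regions. For the standard facts on sphere systems, which rest on work of Laudenbach, see [Hat].

A cooriented wall has a class in $H^1(\mathbb M;\mathbb Z)$. Fix a primitive class $x$. Let $C_x$ be the simplicial complex of systems all of whose walls, suitably cooriented, have class $x$.

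**Theorem 4.1.** *If $r\ge4$, then $C_x$ is connected and simply connected.*

For surfaces, connectivity is due to Putman, and Minahan [Mi] proved that $\widetilde H_k(C_x;\mathbb Z)=0$ for $k\le r-3$. We follow the idea of lowering the weight of a cycle used in [HM, Mi].

A *local system* on a poset is a functor to nonempty sets and bijections, or equivalently a covering of the realization. A connected poset is simply connected if every local system on it has a section.

### 4.1. The local problem

A *balanced manifold of type $(h,m)$* is $\Sigma_h$ or $\#^h(S^1\times S^2)$ with $2m$ open balls removed, where $m$ boundary components are labelled *in* and $m$ are labelled *out*.

A *piece* $P$ of such a manifold $W$ is a union of regions of a system, up to isotopy. Its frontier $\mathrm{fr}\,P$ consists of the walls separating it from its complement. Put
$$\delta(P)=|\mathrm{fr}\,P|+\mathrm{out}(P)-\mathrm{in}(P),$$
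where the last two terms count the boundary components of $W$ in $P$. Call $P$ *negative* if $\delta(P)<0$. A negative piece has a component with at least two in-boundaries, and its complement has a component with at least two out-boundaries.

Let $U(W)$ be the poset of systems for which some union of regions is negative.

**Lemma 4.2.** *If $m=1$, then $U(W)$ is empty. If $m\ge2$, it is nonempty, it is connected unless $W$ is a surface of type $(0,2)$, and it is simply connected when $h+m\ge4$.*

*Proof.* The first claim is clear, so let $m\ge2$. For an arc $\alpha$ joining two distinct in-boundaries, let $P_\alpha$ be a regular neighborhood of the arc and these two boundaries. For an arc $\beta$ joining two distinct out-boundaries, let $P^\beta$ be the complement of the analogous neighborhood. Both pieces have $\delta=-1$.

A local system $\mathcal L$ on $U(W)$ gives a set $\mathcal L(P)=\mathcal L(\mathrm{fr}\,P)$ for each negative piece. An inclusion $P\subset P'$ gives a transport bijection through $\mathcal L(\mathrm{fr}\,P\cup\mathrm{fr}\,P')$, and these bijections are compatible with chains of inclusions.

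For sets of regions of a single system we have
$$\delta(P\cap P')+\delta(P\cup P')\le\delta(P)+\delta(P').$$
So if $P$ and $P'$ are negative, their intersection or their union is negative. Consequently, a choice of elements $s(P)\in\mathcal L(P)$ compatible with inclusions defines a section of $\mathcal L$. Also, $U(W)$ is connected if any two negative pieces are joined by a zigzag of inclusions.

**Surfaces.** Use a hyperbolic metric with geodesic boundary, and geodesic representatives of curves and arcs. Mark one point on each in-boundary. Let $\mathcal A(W)$ be the complex of arc systems that have connected complement and whose arcs each join two distinct marked points. We claim that, whatever the number of unmarked boundary components,
$$\mathcal A(W)\text{ is }(2h+m-3)\text{-connected}. \tag{2}$$

We use Harer's theorem [Wa, Theorem 4.8]. Take two disjoint nonempty sets of boundary points of a genus $h$ surface, together meeting $e$ boundary components. Then the complex of nonseparating systems of arcs from one set to the other is $(2h+e-3)$-connected.

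Thus the subcomplex of $\mathcal A(W)$ spanned by arcs with an end at the first marked point is $(2h+m-3)$-connected. Now add the simplices $\sigma$ that consist entirely of other arcs, in order of dimension $p$. Each step attaches $\sigma*G_\sigma$ along $\partial\sigma*G_\sigma$, where $G_\sigma$ is Harer's complex of the surface cut along $\sigma$. Each cut lowers $2h+e$ by one. So $G_\sigma$ is $(2h+m-p-4)$-connected, and $\partial\sigma*G_\sigma$ is $(2h+m-4)$-connected. This proves (2).

Every simplex of $\mathcal A(W)$ lies in some $P^\beta$, and every negative piece contains some $P_\alpha$. So (2) shows that the poset of negative pieces is connected when $h+m\ge3$.

Now let $h+m\ge4$. We claim that for an edge $\{\alpha,\alpha'\}$, the poset of negative pieces containing both arcs is connected. Let $R$ be a regular neighborhood of the two arcs and the boundaries they meet.

- If the arcs have different pairs of endpoints, then $R$ is negative and is the least such piece.
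- Otherwise, $R$ has two frontier curves. Labelling them *in* makes its complement $W'$ a balanced surface of type $(h-1,m)$. Removing $R$ identifies the pieces containing $R$ with the pieces of $W'$, and preserves $\delta$. The connectivity just proved applies to $W'$.

Transport from $\mathcal L(P_\alpha)$ to $\mathcal L(P_{\alpha'})$ through a negative piece containing both arcs is therefore independent of the piece. Transport around a triangle is trivial, because the triangle lies in a negative piece. By (2), we can choose elements $s_\alpha\in\mathcal L(P_\alpha)$ compatible along all edges.

For negative $P$, define $s(P)$ by transporting $s_\alpha$ for an arc $\alpha\subset P$. We must show that this is independent of $\alpha$. That holds if the arcs in $P$ span a connected subcomplex of $\mathcal A(W)$. Arcs in different components of $P$ are adjacent. So, by (2), connectivity can fail only if exactly one component $P_1$ has at least two in-boundaries, and $P_1$ is planar with exactly two.

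In that case the other components have $\delta\ge0$, so $\delta(P_1)<0$ and $P_1$ is a pair of pants. Enlarge $P_1$ to a connected negative piece $P'$ with one frontier curve, containing all the genus and all in-boundaries but no out-boundary. By (2) for $P'$, the elements $s_\alpha$ with $\alpha\subset P_1$ agree in $\mathcal L(P')$. Hence they agree in $\mathcal L(P_1)$ and in $\mathcal L(P)$. The elements $s(P)$ are compatible with inclusions by construction.

**Three-manifolds.** Here $P_\alpha$ and $P^\beta$ depend only on the homotopy classes of the arcs. By general position, $P_\alpha\subset P^\beta$ for all $\alpha,\beta$. These inclusions map a complete bipartite graph into $U(W)$. Every negative piece lies between some $P_\alpha$ and some $P^\beta$, so $U(W)$ is connected.

A section over this graph extends to all negative pieces. Indeed, for $P_\alpha\subset P\subset P^\beta$, transport from $\alpha$ and from $\beta$ give the same element of $\mathcal L(P)$, which therefore depends on neither. It remains to show that each square $(\alpha,\alpha';\beta,\beta')$ in the graph is null-homotopic when $h+m\ge4$. A square is null whenever some negative piece contains $\alpha,\alpha'$ and misses $\beta,\beta'$.

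Suppose $m\ge3$. If $\alpha$ and $\alpha'$ meet exactly one common boundary sphere, a regular neighborhood of the arcs and the three spheres is such a piece. Any two arcs are linked by a chain of such pairs, so all squares are null.

Suppose $m=2$ and $h\ge2$. Choose a simply connected submanifold containing $\partial W$. This labels the arcs of each kind by $\pi_1W=\langle a_1,\dots,a_h\rangle$. The square $(1,a_1;1,a_2)$ is null: cut off the two in-boundaries and the first summand by one sphere.

Diffeomorphisms of $W$ realize every automorphism of $\pi_1W$. Sliding boundary spheres realizes independent left translations of the two kinds of labels. So $(u,ua;v,vb)$ is null whenever $a,b$ are distinct members of a basis. This covers $(u,ua_i;v,va_j)$ for $i\ne j$. For $i=j$, choose $l\ne i$ and split the square at $ua_ia_l$. Every square is a concatenation of these squares. ∎

### 4.2. Proof of Theorem 4.1

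A *cycle* on a system $\sigma$ is a real combination $z=\sum z_c\,c$ of its cooriented walls having class $x$. Two cycles on $\sigma$ differ by a combination of boundaries of regions. Let $\mathcal P$ be the poset of systems that carry a cycle.

*The inclusion of the face poset of $C_x$ into $\mathcal P$ is null-homotopic.* For surfaces, it factors through the face poset of the contractible complex of cycles of [BBM], which maps to $\mathcal P$ by taking supports.

For spheres, $\mathcal P$ contains the poset of systems whose regions are all simply connected. That poset is contractible, as are its analogues for manifolds with boundary [Hat, §2]. Its members containing a given $\sigma$ form a product of such analogues. So $\mathcal P$ is contractible by Quillen's fiber lemma.

It therefore suffices to extend every local system, and every locally constant function, from $C_x$ to $\mathcal P$.

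*Weights.* Let $w(\sigma)$ be the minimum of $\|z\|=\sum|z_c|$ over the cycles on $\sigma$. Let $\sigma^\circ$ be the union of the supports of the minimizers. Call $\sigma$ *flat* if $\sigma=\sigma^\circ$. Each $\sigma^\circ$ is flat, as is the support of each minimizer.

Two minimizers never have opposite signs at a wall, since their average would have smaller norm. So a flat $\sigma$ has a coorientation for which some minimizer $z^*$ is strictly positive. Perturbing $z^*$ by the boundary of a region shows that every region is balanced, with *in* and *out* given by the coorientation.

The minimizers on $\sigma$ thus form the polytope $F_\sigma$ of all nonnegative cycles. The support of a $d$-dimensional face has $d+1$ regions. In particular, a vertex has nonseparating support and so is integral. Hence $w$ takes positive integer values.

Put $\mathcal P_k=\{\sigma:w(\sigma)\le k\}$. Keeping only the walls of class $\pm x$ retracts $\mathcal P_1$ onto the face poset of $C_x$. It remains to extend a local system $\mathcal L$ from $\mathcal P_{k-1}$ to $\mathcal P_k$ for $k\ge2$.

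*Lowering the weight.* For flat $\sigma$ of weight $k$, put
$$U_\sigma=\{\tau\supset\sigma: w(\tau)<k\}.$$
Let $u$ be a real function on the regions $D$ of a system $\tau\supset\sigma$. The one-sided derivative of the norm at $z^*$ in the direction $\sum u(D)\,\partial D$ is
$$\sum_R\int_{\mathbb R}\delta\big(R\cap\{u>s\}\big)\,ds,$$
where $R$ runs over the regions of $\sigma$. Since the norm is convex,
$$\tau\in U_\sigma\iff \tau|_R\in U(R)\text{ for some region }R\text{ of }\sigma. \tag{3}$$

If every region had $m=1$, all walls of $\sigma$ would be homologous and $x$ would be divisible by $k$. So some region has $m\ge2$, and $U_\sigma\ne\emptyset$.

*Vertices.* The support of a vertex $z$ of $F_\sigma$ has one region, with $m\ge2$ and $h+m=r$. By Lemma 4.2, $U_{\operatorname{supp}z}$ is connected and simply connected. Let $\Gamma_z$ be the set of sections of $\mathcal L$ over it. Evaluation at any $\tau$ is a bijection $\Gamma_z\to\mathcal L(\tau)$.

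*Edges.* Let $z,z'$ span an edge with support $\eta$. We claim that the bijection
$$\Gamma_z\cong\mathcal L(\tau)\cong\Gamma_{z'}$$
is independent of $\tau\in U_\eta$. It is locally constant in $\tau$, so the claim holds when $U_\eta$ is connected.

Let $R_1,R_2$ be the regions of $\eta$, where $R_1$ has $m\ge2$. If $R_2$ also has $m\ge2$, then (3) shows that $U_\eta$ is connected, since systems in the two regions can be changed independently. If $R_2$ has $m=1$, then $U_\eta$ deformation retracts to $U(R_1)$. By Lemma 4.2, the only remaining case is that of a surface in which $R_1$ has type $(0,2)$ and $R_2$ has type $(r-2,1)$.

Since $r-2\ge2$, there is a curve $c\subset R_2$ that separates its two boundary components and leaves positive genus on both sides. The system $\eta\cup c$ is flat of weight $k$, and its polytope is a triangle $zz'z''$. The supports of $zz''$ and $z''z'$ each have a region of type $(h,2)$ with $h\ge1$, so the claim holds for those edges. Composing, we see that the bijection for $zz'$ is the same for all $\tau\in U_\eta$ containing $c$. Every component of $U_\eta$ contains such a $\tau$. This proves the claim.

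*The extension.* The edge graph of a polytope is connected. So for flat $\sigma$ of weight $k$, the sets $\Gamma_z$, for the vertices $z$ of $F_\sigma$, all restrict to the same set $\Gamma_\sigma$ of sections over $U_\sigma$. For any $\sigma$ of weight $k$, define $\mathcal L(\sigma)=\Gamma_{\sigma^\circ}$.

If $\sigma\subset\tau$ and $w(\tau)<k$, use evaluation at $\tau$ as the structure map. If $w(\tau)=k$, then $\sigma^\circ\subset\tau^\circ$, and we use restriction of sections. These maps are bijections and are compatible with composition. This extends $\mathcal L$ to $\mathcal P_k$.

A locally constant function on $\mathcal P_{k-1}$ also extends: give $\sigma$ its value on $U_{\sigma^\circ}$, which lies in a connected set $U_{\operatorname{supp}z}$. ∎

## 5. Proof of Theorem A

The group $\mathcal I_g^1$ maps onto $\mathcal I_g$, and the kernel is the fundamental group of the unit tangent bundle of $\Sigma_g$, which is of type $\mathrm F_\infty$. So it suffices to treat $N=\mathcal I_g$.

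This group is finitely generated [J2], and $\mathrm{Mod}_g$ is of type $\mathrm F_\infty$. Let $2\le n\le g-2$, and assume inductively that $N$ is of type $\mathrm F_{n-1}$. We apply Corollary 3.2.

Write $t_x$ for the transvection along a primitive class $x$, identifying homology with cohomology. The long root subgroups of $\mathrm{Sp}_{2g}(\mathbb Z)$ are generated by such transvections. Each short root subgroup is generated by $t_{u+v}t_u^{-1}t_v^{-1}$, where $u,v$ are distinct orthogonal members of a symplectic basis. The three factors commute. By Lemma 2.1, it suffices to verify (S) for $t_x$.

Choose $\epsilon>0$ so that distinct simple closed geodesics of length less than $2\epsilon$ on a hyperbolic surface are disjoint. Let $\mathcal U$ be the open subset of Teichmüller space where some curve of class $x$ has length less than $\epsilon$.

The sets $\{\ell_c<\epsilon\}$, for $c$ of class $x$, cover $\mathcal U$ with nerve $C_x$. Their nonempty intersections are contractible by Fenchel–Nielsen coordinates, so $\mathcal U\simeq C_x$. By Theorem 4.1, Minahan's acyclicity theorem and the Hurewicz theorem, $\mathcal U$ is $(n-1)$-connected. Minahan's theorem is needed only for $n\ge3$.

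The group $N$ acts freely and properly on $\mathcal U$. So $V=\mathcal U/N$ has an $n$-connected classifying map $\pi:V\to B$.

**Lemma 5.1.** *There is a homeomorphism $\Psi$ of $V$ inducing the outer automorphism $t_x$ of $N$, such that $\bigcup_{k\in\mathbb Z}\Psi^k(D)$ is relatively compact for each compact $D\subset V$.*

*Proof.* For $y\in\mathcal U$ and curves $c$ of class $x$, let $\rho_c(y)$ be proportional to $\max(\epsilon-\ell_c(y),0)$, normalized so that $\sum_c\rho_c(y)=1$. Let $\phi_s(y)$ be obtained by a Fenchel–Nielsen twist of $s\rho_c(y)$ full turns along each $c$. Choose the direction so that one full turn is the action of the Dehn twist $T_c$.

This twisting preserves all the functions $\rho_c$. Indeed, curves that do not cross the twisting curves keep their lengths, and curves that do cross them stay long. So $\phi_s$ is a continuous flow, commuting with the stabilizer of $x$ in $\mathrm{Mod}_g$.

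All the twists $T_c$ induce the same homeomorphism $T$ of $V$. Put $\Psi=T\phi_{-1}$, which is isotopic to $T$. For $k\in\mathbb Z$, let $k_c=\lfloor k\rho_c(y)\rfloor$. Then
$$\Psi^k[y]=T^{\,k-\sum k_c}[y'],\qquad 0\le k-\sum k_c\le3g-3,$$
where $y'$ is obtained from $y$ by at most one turn along each short curve of class $x$. As $y$ ranges over a compact subset of $\mathcal U$, only finitely many curves occur. So $y'$ stays in a compact subset of $\mathcal U$ independent of $k$. ∎

Since $\pi$ is $n$-connected and $\dim Y\le n-1$, there is a map $\iota:Y\to V$ with $\pi\iota$ homotopic to the inclusion. For the same reason there are free homotopies $\iota f_\pm\simeq\Psi^{\pm1}\iota$. Also, $\iota_*$ kills $M$.

Let $K\subset M$ be finite. Choose a compact $D\subset V$ containing these two homotopies and null-homotopies of the elements of $\iota_*K$. Put
$$O=\bigcup_k\Psi^k(D),\qquad L=\ker\big(\iota_*:\Pi\to\pi_{n-1}(O)\big).$$
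Then $K\subset L\subset M$. Since $\Psi(O)=O$, we have $f_{\pm*}(L)\subset L$.

By Lemma 5.1, the set $\pi(O)$ lies in a finite subcomplex $B_0\supset Y$ of $B$. Enlarge $B_0$ to contain the homotopy from $\pi\iota$ to the inclusion. Then $L$ dies in $\pi_{n-1}(B_0)$, so $L\subset\langle\!\langle K'\rangle\!\rangle$ for a finite $K'$. This proves (S), and Theorem A follows. ∎

## 6. Proof of Theorem B

### 6.1. Two group-theoretic lemmas

Let $\chi:E\to\mathbb Z$ be onto. Call $E$ *approximable* if every homomorphism from a finitely presented group to $E$ factors through some $E'\to E$ for which the kernel of $E'\to\mathbb Z$ is finitely presented. Equivalently, any finitely many elements of $E$, with any finitely many relations among them, lift to such an $E'$.

**Lemma 6.1.** *Approximability is preserved by:*

1. *direct limits;*
2. *killing an element $\rho\in\ker\chi$ that commutes with some $\tau\in\chi^{-1}(1)$;*
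3. *forming an HNN extension over a subgroup $H$ with $\chi(H)=\mathbb Z$ and $H\cap\ker\chi$ finitely generated, where $\chi$ extends by sending the stable letter to $0$.*

*Proof.* Part 1 holds because a map from a finitely presented group factors through a term of the direct system. In parts 2 and 3, any finitely many relations of the new group follow from finitely many relations of $E$ and the new defining relations. Lift those relations of $E$ to some $E'$ with finitely presented kernel $N'$, together with the further data specified below.

For part 2, also lift $\rho$, $\tau$ and their commutation relation. The normal closure of the lift $\rho'$ in $E'$ equals its normal closure in $N'$. So killing $\rho'$ leaves a finitely presented kernel.

For part 3, choose $\tau\in H\cap\chi^{-1}(1)$ and generators $h_1,\dots,h_k$ of $H\cap\ker\chi$. Write $\tau^{\pm1}h_i\tau^{\mp1}=w_i^\pm(h_1,\dots,h_k)$. Lift these elements and relations for both embeddings of $H$, obtaining $\tau',h_i'$ and $\tau'',h_i''$.

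By Bass–Serre theory, the kernel of $\chi$ on $\langle E',e\mid e\tau'e^{-1}=\tau''\rangle$ is $N'*\mathbb Z$. The normal closure in this kernel of the finitely many elements $eh_i'e^{-1}(h_i'')^{-1}$ is invariant under $(\tau'')^{\pm1}$, by the lifted relations. Killing these elements therefore leaves a finitely presented kernel. ∎

For a group $\Gamma$ of type $\mathrm F_n$, let $\Sigma^n(\Gamma)$ be its homotopical Bieri–Neumann–Strebel–Renz invariant, viewed as a cone of nonzero real characters. We use the following facts.

- $\Sigma^n(\Gamma)$ is open. A subgroup containing $[\Gamma,\Gamma]$ is of type $\mathrm F_n$ if and only if every nonzero character vanishing on it lies in $\Sigma^n(\Gamma)$ [Re].
- A character of an HNN extension lies in $\Sigma^2$ if it restricts into $\Sigma^2$ of the base group and into $\Sigma^1$ of the edge group [Mei].
- A character of a product of two finitely generated groups lies in $\Sigma^1$ if it is nonzero on both factors.

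Let $A$ be free on $a_1,\dots,a_p$. For a finite set $\Lambda\subset\mathrm{IA}(A)$, let
$$\Gamma_\Lambda=(A\times A)\rtimes\mathbb F(\Lambda),$$
where the free group on $\Lambda$ acts diagonally. Define $\mu:\Gamma_\Lambda\to A^{\rm ab}$ by $\mu(u,u',\lambda)=[u]-[u']$.

**Lemma 6.2.** *If $p\ge3$, then $\ker\mu$ is finitely presented for all sufficiently large $\Lambda$.*

*Proof.* Call a nonzero $\xi:A^{\rm ab}\to\mathbb R$ *good for $\Lambda$* if both $\xi\mu$ and $-\xi\mu$ lie in $\Sigma^2(\Gamma_\Lambda)$. This is an open condition. It persists when $\Lambda$ grows, since adding an element forms an HNN extension over $A\times A$. Being good for some $\Lambda$ is invariant under $\mathrm{Aut}(A)$.

We first treat the exponent sum $\xi_1$ of $a_1$. For $i,j\ge2$ and $k\in\mathbb Z$, put
$$d=(a_1,a_1),\qquad l_i=(a_i,1),\qquad m_{j,k}=d^k(1,a_j)d^{-k}.$$
The kernel of $\xi_1\mu$ in $A\times A$ has generators $d,l_i,m_{j,0}$ and defining relations $[l_i,m_{j,k}]=1$. The kernel in $\Gamma_\Lambda$ has in addition the generators $\Lambda$ and finitely many conjugation relations.

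Let $\Lambda$ contain the following automorphisms, for distinct $i,j\ge2$, each fixing the other basis elements:
$$\varphi_j:a_j\mapsto a_1a_ja_1^{-1},\qquad \psi_{ij}:a_j\mapsto a_ja_1a_ia_1^{-1}a_i^{-1}.$$
Keep only the conjugation relations and the commutation relations with $k=0$. For $i\ne j$, conjugating $[l_i,m_{j,0}]=1$ by $\varphi_j^k$ gives $[l_i,m_{j,k}]=1$. Conjugating this by $\psi_{ij}$ shows that $l_i$ commutes with $m_{i,k+1}m_{i,k}^{-1}$ for every $k$. Hence $l_i$ commutes with every $m_{i,k}$. So $\ker(\xi_1\mu)$ is finitely presented, and $\xi_1$ is good.

If $\xi$ is not proportional to $\xi_1$, choose $i\ge2$ with $\xi(a_i)\ne0$. The automorphisms $a_1\mapsto a_1a_i^k$ carry $\xi$ to $\xi+k\xi(a_i)\xi_1$, which converges projectively to $\xi_1$. So every $\xi$ is good for some $\Lambda$. By compactness of projective space, one $\Lambda$ works for all $\xi$. ∎

### 6.2. Stability of transvections

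The group $\mathrm{IA}_r$ maps onto $N=\mathrm{IO}_r$ with kernel $\mathbb F_r$, so it suffices to treat $N$. We apply Corollary 3.2 with $n=2$, taking $G$ to be the finitely presented preimage of $\mathrm{SL}_r(\mathbb Z)$ in $\mathrm{Out}(\mathbb F_r)$.

A root subgroup is generated by $t:y\mapsto y+x(y)v$, with $x$ primitive and $x(v)=0$. Let $E$ be the preimage of $\langle t\rangle$, and let $\chi:E\to\langle t\rangle\cong\mathbb Z$ be the projection. We show that $E$ is approximable, using its action on the sphere complex $C_x$.

*Stabilizers.* A simplex $\sigma$ of $C_x$ cuts $\#^r(S^1\times S^2)$ into a cycle of regions with nontrivial free fundamental groups $A_i$, and $\ker x=\bigoplus A_i^{\rm ab}$. The subgroup of $\mathrm{Out}(\mathbb F_r)$ fixing each cooriented wall is $\prod_i(A_i\rtimes\mathrm{Aut}(A_i))$. This is the standard description of the stabilizer of a free splitting [Le]. An element $(u_i,\varphi_i)_i$ acts by $\varphi_i$ on $A_i^{\rm ab}$ and adds $\sum[u_i]$ to the class of a fixed loop running once around the cycle.

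Since $E$ fixes $x$ and acts trivially on $\ker x$, its simplex stabilizers fix their simplices pointwise. The description above gives
$$\chi(E_\sigma)=\mathbb Z,\qquad E_\sigma\cap N=\prod_i\big([A_i,A_i]\rtimes\mathrm{IA}(A_i)\big).$$
The latter group is finitely generated. Indeed, $\mathrm{IA}(A_i)$ is finitely generated and contains the inner automorphisms, and $[A_i,A_i]$ is normally generated by finitely many commutators.

The group $\mathrm{Out}(\mathbb F_r)$ is transitive on cooriented nonseparating spheres, and a vertex stabilizer maps onto the stabilizer of $x$ in $\mathrm{GL}_r(\mathbb Z)$. Hence $N$ is transitive on the vertices of $C_x$.

*The vertex stabilizer $E_0$ is approximable.* Here $A$ has rank $r-1\ge3$, and
$$E_0=\{(u,\varphi)\in A\rtimes\mathrm{IA}(A):[u]\in\mathbb Zv\}.$$
Take $\Lambda$ as in Lemma 6.2, large enough to generate $\mathrm{IA}(A)$. Map $\Gamma_\Lambda$ onto $A\rtimes\mathrm{IA}(A)$ by
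$$(u,u')\mapsto(uu'^{-1},\mathrm{ad}\,u'),\qquad \lambda\mapsto(1,\lambda).$$
This map is injective on the normal subgroup $A\times A$, so its kernel commutes with $A\times A$. Thus $E_0$ is obtained from $\mu^{-1}(\mathbb Zv)$ by killing elements of $\ker\mu$ that commute with $(u,1)$, where $[u]=v$. The group $\mu^{-1}(\mathbb Zv)$ is approximable by Lemma 6.2, so $E_0$ is approximable by Lemma 6.1.

*The group $E$ is approximable.* Let $\widehat E$ be the extension of $E$ obtained by lifting its action to the universal covering tree of the 1-skeleton of $C_x$. It is a multiple HNN extension of $E_0$ over edge stabilizers, with stable letters in $\ker\chi$. So it is approximable by parts 1 and 3 of Lemma 6.1.

By Theorem 4.1, the kernel of $\widehat E\to E$ is normally generated by loops around 2-simplices. For such a simplex $\sigma$, take $\tau\in E_\sigma$ with $\chi(\tau)=1$. It fixes $\partial\sigma$ pointwise, so a lift of $\tau$ commutes with the corresponding loop. Parts 1 and 2 of Lemma 6.1 show that $E$ is approximable.

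*Verification of (S).* Fix $\tau\in E$ with $\chi(\tau)=1$, and let $f_\pm$ realize conjugation by $\tau^{\pm1}$. Let $K\subset M$ be finite. Approximability gives $E'\to E$ with finitely presented $N'=\ker(E'\to\mathbb Z)$, a lift $\tau'$ of $\tau$, and a lift $\iota:\Pi\to N'$ of $\Pi\to N$, such that
$$\iota(K)=1,\qquad \iota(f_{\pm*}y)=(\tau')^{\pm1}\iota(y)(\tau')^{\mp1}\quad(y\in\Pi).$$
These are finitely many conditions, since $\Pi$ is finitely generated. The group $L=\ker\iota$ contains $K$ and is preserved by $f_{\pm*}$.

Since $N'$ is finitely presented, $N'\to N$ lifts to $\Pi/\langle\!\langle K'\rangle\!\rangle$ for some finite $K'\subset M$. After enlarging $K'$, the composite of this lift with $\iota$ is the projection. Hence $L\subset\langle\!\langle K'\rangle\!\rangle$. This proves (S) and Theorem B. ∎

## 7. Proof of Theorem C

By Theorem A, the group $\mathcal I=\mathcal I_g^b$ has a classifying space $B$ with finite $n$-skeleton $Z$. We show that every nonzero character $\chi:\mathcal I\to\mathbb R$ lies in $\Sigma^n(\mathcal I)$.

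Choose a continuous $h:\widetilde B\to\mathbb R$ with $h(\gamma y)=\chi(\gamma)+h(y)$. By Renz's criterion [Re], it suffices to find an equivariant cellular map $\phi:\widetilde Z\to\widetilde Z$ with $h\phi\ge h+1$.

Let $\mathcal T$ be Teichmüller space. For $b=1$, use geodesic boundary with a marked point, as in [Ku]. The group $\mathcal I$ acts freely and properly on $\mathcal T$. Let $\mathcal U'\subset\mathcal T$ be the set where both curves of some genus one bounding pair have length less than $\epsilon$. Give a pair $\{c,c'\}$ a weight proportional to
$$\max(\epsilon-\ell_c,0)\,\max(\epsilon-\ell_{c'},0),$$
normalized to have total one. As in §5, these weights define an equivariant map from $\mathcal U'$ to the nerve of its cover by pairs, and this map is a homotopy equivalence.

Putman [Pu] proved that the complex of isotopy classes of disjoint orientation-preserving embeddings $\Sigma_2^1\to\Sigma_g^b$ is $\frac{g-5}{3}$-connected. It is therefore $(n-1)$-connected and receives an equivariant map from $\widetilde Z$. Fixing a genus one bounding pair in $\Sigma_2^1$ maps this complex equivariantly to the nerve. Since $\widetilde Z$ is a free complex, we obtain an equivariant map $\iota:\widetilde Z\to\mathcal U'$. By cocompactness, only finitely many $\mathcal I$-orbits of pairs have positive weight on its image.

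We now use the Zariski density argument of [CEP]. Genus one bounding pair maps are all conjugate in the mapping class group and generate $\mathcal I$ [J1]. Also, $H_1(\mathcal I;\mathbb R)$ is an algebraic representation of $\mathrm{Sp}_{2g}$ [J3]. So for each such map $\beta$, the function $q\mapsto\chi(q\cdot[\beta])$ is a nonzero polynomial on the irreducible variety $\mathrm{Sp}_{2g}$. The integer points are Zariski dense, and $\Sigma^n(\mathcal I)$ is invariant under automorphisms. Replacing $\chi$ by a translate, we may assume that it is nonzero on the bounding pair maps of our finitely many orbits.

For each of these pairs, let $\beta$ be the one of its two bounding pair maps with $\chi(\beta)>0$, and let $\rho_\beta$ be its weight at $\iota(y)$. Define $\iota_s(y)$ by applying to $\iota(y)$ the commuting fractional twists $\beta^{s\rho_\beta}$. Each $\iota_s$ is continuous and equivariant. For $y$ in a fixed finite subcomplex,
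$$\iota_s(y)\in\gamma D,\qquad \gamma=\prod_\beta\beta^{\lfloor s\rho_\beta\rfloor},$$
where $D\subset\mathcal T$ is compact and independent of $s$. Moreover, $\chi(\gamma)\to\infty$ uniformly as $s\to\infty$.

Fix an equivariant map $\pi:\mathcal T\to\widetilde B$. Choose an equivariant cellular approximation $\phi_s:\widetilde Z\to\widetilde Z$ of $\pi\iota_s$ that sends each subcomplex into the smallest subcomplex containing its image under $\pi\iota_s$. Since $\pi(D)$ lies in a finite subcomplex, $h\phi_s-h\to\infty$ uniformly. Hence $\chi\in\Sigma^n(\mathcal I)$. ∎
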